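\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{oprob}[thm]{Open Problem}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Gf}{\mathrm{Gf}}
\newcommand{\tp}{\mathrm{tp}}

\title{On the First-Order Transduction Hierarchy of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the graphs embeddable in a given surface can be obtained
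from a minor-closed class by a first-order transduction: this is possible
only if the class already contains them. In particular, toroidal graphs are
not a transduction of planar graphs, and the transduction order on surfaces
is the inclusion order. The obstructions have maximum degree~$3$.
The same construction shows that, for every $t\geq4$, the subcubic graphs
without a $K_{t+1}$-minor are not a transduction of the graphs without a
$K_t$-minor. It also gives subcubic $n$-vertex graphs that are one edge away
from being planar and have local crossing number $\Omega(n^{1/8}/\log n)$.
\end{abstract}

\section{Introduction}

\emph{Transductions} are the usual means of saying that one class of graphs
can be encoded in another. A transduction colours its input, makes a fixed
number of copies of it, and uses fixed formulae to define a new graph on the
result. We write $\calD\sqsubseteq\calC$ if a single \emph{first-order}
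transduction produces every member of~$\calD$ from some member of~$\calC$.
This preorder underlies much of the current work on first-order model
checking and on the structure of dense graphs \cite{BNOS,Pil,DGP,DMT}.
It is nevertheless hard to prove that $\calD\not\sqsubseteq\calC$, even for
very familiar classes.

For monadic second-order logic with quantification over edge sets, the
corresponding preorder was determined by Blumensath and Courcelle~\cite{BC}.
Their central observation is that the output of a transduction has a
decomposition of bounded width \emph{indexed by the input itself}. In their
setting the input is a tree. Each incidence of the output is routed through
this tree, and a count of logical types shows that few vertices are routed
through any one node. Together with excluded minor theorems, this turns
questions about transductions into questions about minors. For instance, a
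minor-closed class encodes all planar graphs only if it contains them.

The monadic hierarchy ends with the planar graphs, since grids encode
everything. For first-order logic it continues, and the obvious candidates
for further levels are the classes~$\calE_\Sigma$ of graphs embeddable in a
surface~$\Sigma$. This leads to the following problem
(see \cite{Pil,GPP,HJb}), which does not arise in~\cite{BC}.
\begin{quote}
Are the toroidal graphs a first-order transduction of the planar graphs?
More generally, for which surfaces is
$\calE_\Sigma\sqsubseteq\calE_\Gamma$?
\end{quote}

Let us recall the closest results. Gajarsk\'y, Pilipczuk, and
Pokr\'yvka~\cite{GPP} and, independently, Hlin\v en\'y and
Jedelsk\'y~\cite{HJa} proved that three-dimensional grids are not a
transduction of any class~$\calE_\Sigma$. Their arguments use properties
that all surfaces share. Gajarsk\'y, G\l adkowski, Jedelsk\'y, Pilipczuk, and
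Toru\'nczyk~\cite{GGJPT} described weakly sparse transductions of classes of
bounded expansion by congested shallow minors. Comparing weak colouring
numbers, they deduced that the tree-width hierarchy is strict and that the
graphs without a $K_{t+2}$-minor are not a transduction of those without a
$K_t$-minor. Hlin\v en\'y and Jedelsk\'y~\cite{HJb} translated this
description into the language of drawings, where for bounded degree it means
few crossings per edge, and proposed it as an approach to the torus.
To our knowledge, no two connected surfaces have been separated so far.

In this article we solve the problem for all surfaces, and with an arbitrary
minor-closed class in place of~$\calE_\Gamma$. We prove the following.
\begin{itemize}
\item A minor-closed class~$\calM$ satisfies
  $\calE_\Sigma\sqsubseteq\calM$ if and only if
  $\calE_\Sigma\subseteq\calM$. The inclusion already follows if the subcubic
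  members of~$\calE_\Sigma$ are a transduction of~$\calM$.
\item For every $t\geq4$, the subcubic graphs without a $K_{t+1}$-minor are
  not a transduction of the graphs without a $K_t$-minor.
\item There are subcubic graphs with $n$~vertices that become planar when one
  edge is deleted, but for which every drawing in the plane has an edge with
  $\Omega(n^{1/8}/\log n)$ crossings.
\end{itemize}
The last statement contrasts with the fact that the \emph{total} number of
crossings can be kept linear for graphs of bounded degree that are
toroidal~\cite{PT} or exclude a fixed minor~\cite{WT}.

The proof has two steps, like that of Blumensath and Courcelle: decompose the output
over the input, then argue about minors. For first-order transductions the
decomposition has an additional property, namely that each vertex of the
output occurs in a bounded number of bags. This step is a special case of the
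description in~\cite{GGJPT}. The new part is the second step. Given a
graph~$H$ on~$\Sigma$, we replace its vertices by grids of \emph{very
different sizes} and its edges by forests of logarithmic height. Two grids of
the same size can be laid on top of each other. A row of a small grid,
however, is too short to obstruct more than a tiny fraction of the rows of a
large one. Consequently, a randomly chosen copy of~$H$ survives as a minor of
the input.

Sections \ref{sec:prelim}~and~\ref{sec:fo} fix the terminology and recall the
locality of first-order logic. Section~\ref{sec:minors} introduces
decompositions over graphs, and Section~\ref{sec:dectrans} obtains them from
transductions. The main theorem is stated in Section~\ref{sec:hierarchy} and
proved in Section~\ref{sec:strict}. Section~\ref{sec:near} treats excluded
cliques and crossings, and Section~\ref{sec:concl} lists some remaining
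questions.

\section{Preliminaries}\label{sec:prelim}

We write $[n]$ for $\{0,\dots,n-1\}$. Graphs are finite, simple, and
undirected. A graph is \emph{subcubic} if its maximum degree is at most~$3$,
and $\calC^{(3)}$ denotes the class of subcubic members of~$\calC$. A set of
vertices is \emph{connected} if it is nonempty and induces a connected
subgraph. Two edges are \emph{disjoint} if they have no common end.

Structures are finite, and all members of a class of structures have the same
finite relational signature. The \emph{Gaifman graph} $\Gf(\frakA)$ has the
domain~$A$ of~$\frakA$ as its vertex set. Two distinct elements are adjacent
if they occur together in a tuple of some relation. The Gaifman graph of a
graph is the graph itself.

A \emph{surface} is a nonempty compact $2$-manifold without boundary. It need
not be orientable or connected. The class~$\calE_\Sigma$ of graphs embeddable
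in a surface~$\Sigma$ is closed under minors. We refer to~\cite{MT} for
standard facts on embeddings. A graph is \emph{near-planar} if it can be made
planar by deleting at most one edge.

\section{First-order logic and transductions}\label{sec:fo}

Since all our outputs are graphs, we can use the following normal form.

\begin{defi}\label{def:trans}
A \emph{transduction}~$\tau$ consists of a number $c\geq1$, a finite
list~$\bar P$ of new unary predicates, and first-order formulae $\delta_i(x)$
and $\varphi_{ij}(x,y)$, for $i,j\in[c]$, over the input signature expanded
by~$\bar P$. We require that $\varphi_{ij}(x,y)$ is equivalent to
$\varphi_{ji}(y,x)$.

Every expansion~$\frakA^+$ of a structure~$\frakA$ by the predicates~$\bar P$
determines a graph. Its vertices are the pairs $(a,i)\in A\times[c]$ with
$\frakA^+\models\delta_i(a)$. Distinct vertices $(a,i)$ and $(b,j)$ are
adjacent if $\frakA^+\models\varphi_{ij}(a,b)$. We call~$a$ the \emph{origin}
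of $(a,i)$. Let $\tau(\frakA)$ be the class of graphs isomorphic to one
obtained in this way. We write $\calD\sqsubseteq\calC$ if
$\calD\subseteq\bigcup_{\frakA\in\calC}\tau(\frakA)$ for some
transduction~$\tau$.
\end{defi}

The monadic theory rests on a composition lemma for subtrees. Its well-known
first-order counterpart only requires that all \emph{short} paths between two
elements are cut.

\begin{defi}
A set $S\subseteq A$ \emph{$r$-separates} a pair $(a,b)$ of elements
of~$\frakA$ if $a\neq b$ and every path of length at most~$r$ from $a$ to~$b$
in $\Gf(\frakA)$ has a vertex in~$S$. This vertex may be $a$ or~$b$.
\end{defi}

\begin{lem}\label{lem:local}
For every finite set~$\Phi$ of first-order formulae $\varphi(x,y)$ there is a
number~$r$ such that, for every~$w$, there is a number~$T$ with the following
property. For every structure~$\frakA$ and every $S\subseteq A$ with
$|S|\leq w$, there is a map $\tp_S:A\to[T]$ such that
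\[
  \frakA\models\varphi(a,b)\quad\Longleftrightarrow\quad
  \frakA\models\varphi(a',b')
\]
whenever $\varphi\in\Phi$, the set~$S$ $r$-separates both $(a,b)$ and
$(a',b')$, and we have $\tp_S(a)=\tp_S(a')$ and $\tp_S(b)=\tp_S(b')$.
\end{lem}

\begin{proof}
Let $q$ bound the quantifier ranks in~$\Phi$. Set $\rho:=7^q$ and
$r:=2\rho+1$. Given~$S$, enumerate its elements and define a
structure~$\frakA_S$ on~$A$ as follows. It has a predicate~$\{s\}$ for each
$s\in S$. For each relation~$R$ of~$\frakA$, and each way of filling a proper
subset of its positions with elements of~$S$, it has the relation consisting
of those tuples over $A\setminus S$ that complete this filling to a tuple
of~$R$. Every edge of $\Gf(\frakA_S)$ is an edge of $\Gf(\frakA)-S$. Hence a
pair that is $r$-separated by~$S$ has distance greater than~$r$
in~$\frakA_S$.

The relations of~$\frakA$ have quantifier-free definitions in~$\frakA_S$ that
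depend only on the isomorphism type of the enumerated substructure on~$S$.
So each $\varphi\in\Phi$ translates into a formula~$\varphi'$ of rank at
most~$q$ over~$\frakA_S$. For fixed~$w$, only finitely many signatures and
formulae~$\varphi'$ occur.

By Gaifman's theorem~\cite{Gai}, a formula $\varphi'(x,y)$ of rank at
most~$q$ is equivalent to a Boolean combination of sentences and of formulae
relativised to the $\rho$-neighbourhood of $\{x,y\}$. Let $q'$ bound the
ranks of all the local formulae that occur. If $a$~and~$b$ have distance
greater than $2\rho+1$, then the substructure induced on this neighbourhood
is the disjoint union of the $\rho$-balls around $a$ and~$b$. By the
composition theorem for disjoint unions (see~\cite{Lib}), its theory of
rank~$q'$, with $a$~and~$b$ as constants, is determined by the rank~$q'$
theories of the two balls with their centres as constants. We let $\tp_S(a)$
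encode the theory of the ball around~$a$. The number of such theories is
bounded in terms of $\Phi$ and~$w$.
\end{proof}

\section{Minors and graph decompositions}\label{sec:minors}

We denote by $\Min(\calC)$ the class of minors of graphs in~$\calC$. The
definition of a tree decomposition still makes sense when the index tree is
replaced by an arbitrary graph \cite{DK,WT}.

\begin{defi}
A \emph{decomposition} of a graph~$X$ \emph{over} a graph~$G$ is a family
$(U_g)_{g\in V(G)}$ of subsets of~$V(X)$, called \emph{bags}, such that
\begin{itemize}
\item for each $x\in V(X)$, the set $B_x:=\{g : x\in U_g\}$ is connected
  in~$G$, and
\item the two ends of each edge of~$X$ lie in a common bag.
\end{itemize}
It is \emph{$k$-bounded} if $|U_g|\leq k$ and $|B_x|\leq k$ for all $g$
and~$x$.
\end{defi}

\begin{rem}
The bound on~$|B_x|$ is essential. Every graph on~$[n]$ has a decomposition
over the $n\times n$ grid with bags $U_{(i,j)}:=\{i,j\}$.
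\end{rem}

In a bounded decomposition, each vertex shares a bag with few others. We are
looking for graphs that contain a copy of a given graph~$H$ whose unrelated
parts never share a bag.

\begin{defi}
Let $H$ and~$X$ be graphs.

(a) A \emph{tracing} of~$H$ in~$X$ consists of vertices $y_v\in V(X)$, for
$v\in V(H)$, and connected sets $Y_e\subseteq V(X)$, for $e\in E(H)$, such
that $y_v\in Y_e$ whenever $v$~is an end of~$e$.

(b) A \emph{$k$-conflict relation} on~$X$ is a symmetric relation~$\sim$
on~$V(X)$ in which every vertex is related to at most $k$~vertices. Two sets
$Y,Y'$ \emph{conflict} if $y\sim y'$ for some $y\in Y$ and $y'\in Y'$.
A tracing is \emph{clean} if $Y_e$ and~$Y_f$ do not conflict for any disjoint
edges $e,f$.

(c) The graph~$X$ is \emph{$k$-robust} for~$H$ if every $k$-conflict relation
on~$X$ admits a clean tracing of~$H$. It is \emph{strongly $k$-robust} if, in
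addition, the sets~$Y_e$ can be chosen to avoid any prescribed set of at most
$k$~vertices.
\end{defi}

Let $H''$ be the graph obtained from~$H$ by replacing every edge by a path of
length~$3$.

\begin{lem}\label{lem:minor}
Let $H$ be a graph without isolated vertices, let $k\geq1$, and suppose that
$X-Z$ has a $k$-bounded decomposition over~$G$. Assume that either
\begin{enumerate}[\upshape(i)]
\item $X$ is strongly $k^2$-robust for~$H''$ and $|Z|\leq k$, or
\item $X$ is $k^2$-robust for~$H''$ and $Z=\emptyset$.
\end{enumerate}
Then $H$ is a minor of~$G$.
\end{lem}

\begin{proof}
Let $x\sim x'$ if some bag contains both $x$ and~$x'$. This is a
$k^2$-conflict relation. Fix a clean tracing of~$H''$ that avoids~$Z$, and set
\[
  \hat Y_f:=\bigcup_{x\in Y_f}B_x\,,\qquad\text{for } f\in E(H'')\,.
\]
The set~$\hat Y_f$ is connected in~$G$, because $Y_f$ and all~$B_x$ are
connected and $B_x$~meets~$B_{x'}$ for adjacent $x,x'$. If $f$ and~$f'$ have a
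common end~$v$, then both $\hat Y_f$ and~$\hat Y_{f'}$ contain~$B_{y_v}$. If
they are disjoint, then $\hat Y_f\cap\hat Y_{f'}=\emptyset$, as the tracing
is clean.

For $v\in V(H)$, let $V_v$ be the union of the sets~$\hat Y_f$ over all
edges~$f$ of~$H''$ at~$v$. For $e\in E(H)$, let $M_e:=\hat Y_f$, where $f$~is
the middle edge of the path replacing~$e$. All these sets are connected. The
sets~$V_v$ are pairwise disjoint, so are the sets~$M_e$, and $M_e$
meets~$V_v$ exactly when $v$~is an end of~$e$. For each edge $e=uv$, take a
shortest path in $G[M_e]$ from $V_u$ to~$V_v$. These paths are pairwise
disjoint and their inner vertices lie in no set~$V_z$. Contracting each~$V_v$
to a vertex and each path to an edge, we obtain~$H$.
\end{proof}

We also need a substitute for the ancestors of a node in a tree.

\begin{defi}
Let $G$ be a graph with a linear order on its vertices. We denote by $W_r(a)$
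the set of all vertices~$u$ such that $u$~is the least vertex of some path of
length at most~$r$ from $a$ to~$u$.
\end{defi}

The next theorem says that proper minor-closed classes have bounded
\emph{weak colouring numbers}.

\begin{thm}[\cite{KY,HOQRS}]\label{thm:wcol}
For all $t$ and~$r$ there is a number~$w$ such that every graph without a
$K_t$-minor has a linear order with $|W_r(a)|\leq w$ for all vertices~$a$.
\end{thm}

\begin{lem}\label{lem:wreach}
Let $a\neq b$ be vertices of an ordered graph and $S:=W_r(a)\cap W_r(b)$.
\begin{enumerate}[\upshape(a)]
\item The set~$S$ $r$-separates $(a,b)$.
\item If $S\neq\emptyset$ and $u:=\max S$, then $S\subseteq W_{2r}(u)$.
  Furthermore, $a$~and~$b$ lie in a connected set~$J$ with $|J|\leq2r+1$ such
  that $u\in W_r(g)$ for all $g\in J$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The least vertex of any path of length at most~$r$ from $a$ to~$b$
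belongs to~$S$.

(b) Let $J$ be the vertex set of the union of two paths witnessing
$u\in W_r(a)$ and $u\in W_r(b)$. Their subpaths show that $u\in W_r(g)$ for
$g\in J$. For $s\in S$, follow the first path from $u$ to~$a$ and then a path
witnessing $s\in W_r(a)$. This walk has length at most~$2r$ and, since
$s\leq u$, its least vertex is~$s$. Hence $s\in W_{2r}(u)$.
\end{proof}

\section{Decompositions and transductions}\label{sec:dectrans}

We now decompose the output of a transduction over its input.

\begin{thm}\label{thm:dec}
For every transduction~$\tau$ and every~$t$ there is a number $k\geq1$ with
the following property. If\/ $\Gf(\frakA)$ has no $K_t$-minor and
$X\in\tau(\frakA)$ is subcubic, then there is a set~$Z$ of at most
$k$~vertices such that $X-Z$ has a $k$-bounded decomposition
over~$\Gf(\frakA)$.
\end{thm}

\begin{rem}
This theorem and the count of types in its proof parallel~\cite[Section~5]{BC}, where an incidence is
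routed through the greatest common ancestor of its ends. Below, the vertex
$\max(W_r(a)\cap W_r(b))$ plays the role of that ancestor. This use of the
sets~$W_r$ is due to~\cite{GGJPT}, and for input graphs the theorem follows
from their description by congested shallow minors. We include a proof since
the subcubic case is short.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
We use the notation of Definition~\ref{def:trans}. Lemma~\ref{lem:local},
applied to the formulae~$\varphi_{ij}$, yields a number~$r$.
Theorem~\ref{thm:wcol}, applied to $t$ and~$2r$, yields a number~$w$, for
which Lemma~\ref{lem:local} in turn yields a number~$T$. Set
$N:=12\cdot4^wc^2T^2$.

Let $\frakA^+$ be an expansion defining~$X$. Order
$G:=\Gf(\frakA)=\Gf(\frakA^+)$ so that all sets $W_{2r}(a)$, and hence all
sets $W_r(a)$, have size at most~$w$. Call an edge~$e$ of~$X$ \emph{proper} if
its ends have distinct origins $a,b$. In this case let
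$S(e):=W_r(a)\cap W_r(b)$.

We claim that, for every set~$S$, at most~$N$ proper edges~$e$ satisfy
$S(e)=S$. We may assume that $|S|\leq w$. Orient these edges arbitrarily and
classify an edge from $(a,i)$ to $(b,j)$ by the tuple
$(i,j,\tp_S(a),\tp_S(b))$, computed in~$\frakA^+$. There are at most $c^2T^2$
classes. Let $F$ be one of them.

Colour the vertices of~$G$ red or blue, independently and uniformly. For an
edge of~$F$ from $(a,i)$ to $(b,j)$, the sets $W_r(a)\setminus S$ and
$W_r(b)\setminus S$ are disjoint. So, with probability at least~$4^{-w}$, the
first is entirely red and the second entirely blue. Fix a colouring for which
this holds for all edges of a set $F'\subseteq F$ with $|F'|\geq4^{-w}|F|$.

Fix an edge of~$F'$, say from $(a,i)$ to $(b,j)$, and let $(b',j)$ be the head
of any edge of~$F'$. The colouring shows that $W_r(a)\cap W_r(b')=S$. If
$b'\neq a$, then $S$ $r$-separates both $(a,b)$ and $(a,b')$, by
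Lemma~\ref{lem:wreach}\,(a). Since $\tp_S(b)=\tp_S(b')$,
Lemma~\ref{lem:local} implies that $(b',j)$ is adjacent to $(a,i)$. Thus every
head is either $(a,j)$ or one of the at most three neighbours of $(a,i)$. As
$X$~is subcubic, we obtain $|F'|\leq12$ and $|F|\leq12\cdot4^w$. The claim
follows.

Let $Z$ be the set of ends of the proper edges~$e$ with $S(e)=\emptyset$. Then
$|Z|\leq2N$. For every proper edge~$e$ of $X-Z$, let $J_e$ be the set given by
Lemma~\ref{lem:wreach}\,(b). For a vertex~$x$ of $X-Z$, let $B_x$ consist of
the origin of~$x$ together with all sets~$J_e$, where $e$~is a proper edge of
$X-Z$ at~$x$. Then $B_x$ is connected and $|B_x|\leq6r+4$. If $x$ and~$x'$ are
adjacent, then $B_x$ meets~$B_{x'}$, whether or not the edge is proper. Hence
the bags $U_g:=\{x : g\in B_x\}$ form a decomposition.

It remains to bound their size. If $g\in J_e$, then $u:=\max S(e)$ belongs to
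$W_r(g)$ and $S(e)\subseteq W_{2r}(u)$. For fixed~$g$, this leaves at most
$w2^w$ possibilities for~$S(e)$ and, by the claim, at most $w2^wN$
possibilities for~$e$. Therefore $|U_g|\leq c+2w2^wN$, and we can take
$k:=\max\{6r+4,\ c+2w2^wN\}$.
\end{proof}

\section{The hierarchy of surfaces}\label{sec:hierarchy}

We can now state our main result. It is proved in the next section.

\begin{thm}\label{thm:main}
Let $\Sigma$ be a surface and $\calC$ a class of structures. Then
\[
  \calE_\Sigma^{(3)}\sqsubseteq\calC
  \qquad\text{implies}\qquad
  \calE_\Sigma\subseteq\Min(\Gf(\calC))\,.
\]
\end{thm}

Since $\calD\subseteq\calC$ implies $\calD\sqsubseteq\calC$, the following
two statements are immediate consequences.

\begin{cor}\label{cor:minorclosed}
For every surface~$\Sigma$ and every minor-closed class~$\calM$,
\[
  \calE_\Sigma^{(3)}\sqsubseteq\calM
  \quad\Longleftrightarrow\quad
  \calE_\Sigma\sqsubseteq\calM
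  \quad\Longleftrightarrow\quad
  \calE_\Sigma\subseteq\calM\,.
\]
\end{cor}

\begin{cor}\label{cor:surfaces}
For all surfaces $\Sigma$ and\/~$\Gamma$, we have
$\calE_\Sigma\sqsubseteq\calE_\Gamma$ if and only if
$\calE_\Sigma\subseteq\calE_\Gamma$. In particular, neither the toroidal nor
the projective-planar graphs are a transduction of the planar graphs.
\end{cor}

\begin{rem}
The inclusions between these classes are classical~\cite{MT}. Let $S_g$ be the
sphere with $g\geq0$ handles and $N_g$ the sphere with $g\geq1$ crosscaps.
Corollary~\ref{cor:surfaces} then reads
\begin{align*}
  \calE_{S_g}\sqsubseteq\calE_{S_h} &\iff g\leq h\,, &
  \calE_{N_g}\sqsubseteq\calE_{N_h} &\iff g\leq h\,, &
  \calE_{S_g}\sqsubseteq\calE_{N_h} &\iff 2g<h\,.
\end{align*}
We never have $\calE_{N_g}\sqsubseteq\calE_{S_h}$, because projective-planar
graphs have unbounded orientable genus~\cite{ABY}. So, unlike the hierarchy
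of~\cite{BC}, this one is not linear. For example, the torus and the Klein
bottle are incomparable.
\end{rem}

\section{Strictness of the hierarchy}\label{sec:strict}

In view of Theorem~\ref{thm:dec} and Lemma~\ref{lem:minor}, we have to
construct robust graphs without leaving the surface. Until the proof of
Theorem~\ref{thm:main} we fix
\begin{itemize}
\item a graph~$H$ with $h\geq2$ vertices, none of them isolated,
\item an injective map $\sigma:V(H)\to\{0,\dots,h\}$, and
\item a number $L=2^\ell$ with $\ell\geq1$.
\end{itemize}
We call $\sigma(v)$ the \emph{scale} of~$v$. We set $s_v:=L^{\sigma(v)}$ and
write $d_v$ for the degree of~$v$.

\begin{defi}
A \emph{thickening} of~$H$ is a graph~$X^\circ$ built as follows.

(a) For each vertex~$v$, take a grid~$Q_v$ with $s_v$~rows and
$d_vs_v$~columns. Divide its top row into $d_v$~intervals of $s_v$~vertices,
called \emph{ports}, and assign them bijectively to the edges at~$v$.

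(b) For each edge $e=uv$ with $\sigma(u)<\sigma(v)$, take a forest~$F_e$
consisting of $s_u$~complete binary trees with $s_v/s_u$ leaves each. We
picture the trees side by side in a rectangle, with the $s_u$~roots on one
side and the $s_v$~leaves on the opposite side. Join the roots to the port
of~$e$ in~$Q_u$ by a perfect matching, and join the leaves to the port of~$e$
in~$Q_v$ by a perfect matching. Each matching either preserves or reverses the
left-to-right order.
\end{defi}

The only freedom lies in the order of the ports and the directions of the
matchings. Every thickening has maximum degree at most~$4$ and at most
$2h^2L^{2\max\sigma}$ vertices.

\begin{lem}\label{lem:embed}
\textup{(a)} If $H$ embeds in~$\Sigma$, then so does some thickening of~$H$.

\textup{(b)} Suppose that $H-e$ is planar, where $e=uv$ is an edge with
$\sigma(u)=0$. Then some thickening of~$H$ becomes planar after deleting one
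edge, both ends of which have degree at most~$3$.
\end{lem}

\begin{proof}
(a) A regular neighbourhood of the embedded graph consists of a disc for every
vertex and a band for every edge. Draw~$Q_v$ in the disc of~$v$, with its top
row running along the boundary and with one port facing each band. Draw~$F_e$
in the band of~$e$, with the roots at one end and the leaves at the other. At
each end of the band, one of the two permitted matchings can be added without
crossings.

(b) Proceed in the same way for a planar embedding of $H-e$, reserving an
additional port for~$e$ in each of $Q_u$ and~$Q_v$. Draw~$F_e$ in a short band
that is attached only to the disc of~$v$. Since $s_u=1$, the forest~$F_e$ is a
single tree. The only edge not yet drawn joins its root to a vertex of the
path~$Q_u$. Both vertices have degree at most~$3$.
\end{proof}

Robustness will follow from a first moment estimate.

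\begin{lem}\label{lem:moment}
Let $\sim$ be a $k$-conflict relation and let $Y,Y'$ be independent random
sets of vertices. Suppose that always $|Y|\leq a$, and that
$\Pr[x\in Y']\leq p$ for every vertex~$x$. Then $Y$ and~$Y'$ conflict with
probability at most~$kap$.
\end{lem}

\begin{proof}
Condition on~$Y$. At most $ka$ vertices are related to an element of~$Y$, and
each of them lies in~$Y'$ with probability at most~$p$.
\end{proof}

\begin{prop}\label{prop:robust}
If $L>5kh^5\ell$, then every thickening~$X^\circ$ is $k$-robust for~$H$. If,
in addition, no vertex has scale~$0$, then it is strongly $k$-robust.
\end{prop}

\begin{proof}
Fix a $k$-conflict relation. For each vertex~$v$ choose a row~$R_v$ of~$Q_v$,
and for each edge~$e$ choose a leaf of~$F_e$. All choices are uniform and
independent. Let $y_v$ be the first vertex of~$R_v$.

Consider an edge $e=uv$. Let $T_e$ be the vertex set of the path from the
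chosen leaf of~$F_e$ to the root of its tree. For $z\in\{u,v\}$, one end of
this path is matched to the top vertex of a column of~$Q_z$. Let $A_{z,e}$ be
the union of this column and the row~$R_z$. The set
\[
  Y_e:=A_{u,e}\cup T_e\cup A_{v,e}
\]
is connected and contains $y_u$ and~$y_v$. So we have defined a random tracing
of~$H$.

All trees of~$F_e$ have the same number of leaves. Hence the chosen root is
uniformly distributed, and so is each of the two columns among those below its
port. For every vertex~$x$ of~$X^\circ$, it follows that
\begin{align}
  |A_{z,e}|&\leq(d_z+1)s_z\leq hs_z\,, &
  \Pr[x\in A_{z,e}]&\leq 2/s_z\,, \label{eq:grid}\\
  |T_e|&\leq h\ell+1\leq2h\ell\,, &
  \Pr[x\in T_e]&\leq 1/\min\{s_u,s_v\}\,. \label{eq:tree}
\end{align}

Let $e$ and~$f$ be disjoint edges. The three parts of~$Y_e$ depend only on the
leaf chosen for~$e$ and the rows chosen for its ends. They are therefore
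independent of the three parts of~$Y_f$. Using Lemma~\ref{lem:moment},
\eqref{eq:grid}, and~\eqref{eq:tree}, we show that each of the nine pairs of
parts conflicts with probability at most $4kh\ell/L$. Up to exchanging $e$
and~$f$, there are three cases.

\begin{enumerate}[(1)]
\item \emph{The parts are $A_{v,e}$ and~$A_{z,f}$.} Since $v\neq z$ and
  $\sigma$~is injective, we may assume that $s_z\geq Ls_v$. The probability is
  at most $k\cdot hs_v\cdot2/s_z\leq2kh/L$.
\item \emph{The parts are $T_e$ and~$T_f$.} At most one vertex has scale~$0$,
  so we may assume that both ends of~$f$ have positive scale. The probability
  is at most $k\cdot2h\ell\cdot1/L$.
\item \emph{The parts are $T_e$ and~$A_{z,f}$.} If $\sigma(z)>0$, the
  probability is at most $k\cdot2h\ell\cdot2/L$. If $\sigma(z)=0$, then
  $|A_{z,f}|\leq h$ and both ends of~$e$ have positive scale. Applying
  Lemma~\ref{lem:moment} with $Y=A_{z,f}$, we get the bound $k\cdot h\cdot1/L$.
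\end{enumerate}

The graph~$H$ has at most $h^2/2$ edges and at most $h^4/8$ unordered pairs of
edges. Hence the tracing fails to be clean with probability at most
\[
  \frac{h^4}{8}\cdot9\cdot\frac{4kh\ell}{L}=\frac92\cdot\frac{kh^5\ell}{L}<1\,.
\]

Now suppose that all scales are positive and that a set~$Z$ of at most
$k$~vertices is prescribed. The three parts of~$Y_e$ lie in the disjoint
graphs $Q_u$, $F_e$, and~$Q_v$. So a given vertex belongs to~$Y_e$ with
probability at most~$2/L$, and some~$Y_e$ meets~$Z$ with probability at most
$kh^2/L$. As $h\geq2$, the two failure probabilities add up to at most
$5kh^5\ell/L<1$.
\end{proof}

It remains to lower the degree from $4$ to~$3$.

\begin{cor}\label{cor:subcubic}
Let $L>10kh^5\ell$.
\begin{enumerate}[\upshape(a)]
\item If $H$ embeds in~$\Sigma$ and all scales are positive, then some
  $X\in\calE_\Sigma^{(3)}$ is strongly $k$-robust for~$H$.
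\item If $H-e$ is planar for an edge~$e$ with an end of scale~$0$, then some
  subcubic near-planar graph~$X$ is $k$-robust for~$H$.
\end{enumerate}
In both cases, $X$ does not depend on~$k$ and has at most
$4h^2L^{2\max\sigma}$ vertices.
\end{cor}

\begin{proof}
Take the thickening~$X^\circ$ and the embedding given by
Lemma~\ref{lem:embed}. Split every vertex of degree~$4$ into two adjacent
vertices, each inheriting two edges that are consecutive in the embedding. In
case~(b), the ends of the special edge are not split. The resulting graph~$X$
is subcubic. It embeds in~$\Sigma$ in case~(a) and is near-planar in case~(b).

Let $\pi:V(X)\to V(X^\circ)$ be the map that undoes the splitting. Its fibres
have size at most~$2$, and preimages of connected sets are connected. The
image under~$\pi$ of a $k$-conflict relation on~$X$ is a $2k$-conflict
relation on~$X^\circ$. Proposition~\ref{prop:robust} provides a tracing that
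is clean for the latter. In case~(a), it can be chosen to avoid the image of
the prescribed set. The sets $\pi^{-1}(Y_e)$, together with arbitrary
preimages of the vertices~$y_v$, form the required tracing in~$X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tau$ witness $\calE_\Sigma^{(3)}\sqsubseteq\calC$, and suppose that some
$H\in\calE_\Sigma$ does not belong to $\Min(\Gf(\calC))$. By attaching pendant
edges, we may assume that $H$~has no isolated vertices. For $t:=|V(H)|$, no
graph in $\Gf(\calC)$ has a $K_t$-minor. Let $k$ be the number that
Theorem~\ref{thm:dec} provides for $\tau$ and~$t$.

The subdivision~$H''$ embeds in~$\Sigma$. Give its vertices distinct positive
scales and choose~$L$ sufficiently large. Corollary~\ref{cor:subcubic}\,(a)
yields a graph $X\in\calE_\Sigma^{(3)}$ that is strongly $k^2$-robust
for~$H''$. By assumption, $X\in\tau(\frakA)$ for some $\frakA\in\calC$. Hence
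there is a set~$Z$ of at most $k$~vertices such that $X-Z$ has a $k$-bounded
decomposition over $\Gf(\frakA)$. By Lemma~\ref{lem:minor}, $H$~is a minor
of~$\Gf(\frakA)$, contrary to its choice.
\end{proof}

\section{Excluded cliques and crossings}\label{sec:near}

So far we have not used scale~$0$. It produces graphs whose non-planarity is
caused by a single edge. A transduction can add one edge with the help of its
parameters, but it cannot do so in arbitrarily many components at once.
Let $\calN$ be the class of graphs all of whose components are near-planar.

\begin{thm}\label{thm:near}
For every class~$\calC$ of structures, $\calN^{(3)}\sqsubseteq\calC$ implies
$\calN\subseteq\Min(\Gf(\calC))$.
\end{thm}

\begin{proof}
Let $\tau$ witness $\calN^{(3)}\sqsubseteq\calC$ and suppose that $H\in\calN$
does not belong to $\Min(\Gf(\calC))$. As before, we may assume that $H$~has
no isolated vertices, and we take~$k$ from Theorem~\ref{thm:dec}. Let
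$H_1,\dots,H_p$ be the components of~$H$. Each~$H_i''$ has an edge whose
deletion leaves a planar graph. By Corollary~\ref{cor:subcubic}\,(b), there is
a subcubic near-planar graph~$X_i$ that is $k^2$-robust for~$H_i''$. Let $X$
be the disjoint union of $m$~copies of each~$X_i$, where
\[
  m>k+k^2\sum_{i=1}^p|V(X_i)|\,.
\]
Then $X\in\calN^{(3)}$. So there are $\frakA\in\calC$ and a set~$Z$ of size at
most~$k$ such that $X-Z$ has a $k$-bounded decomposition over
$G:=\Gf(\frakA)$.

At most $k$~copies meet~$Z$, and a copy of~$X_i$ shares a bag with at most
$k^2|V(X_i)|$ other copies. We can therefore choose, one after the other, a
copy~$X_i'$ of each~$X_i$ such that these copies avoid~$Z$ and no two of them
meet a common bag. Let $G_i$ be the subgraph of~$G$ induced by
$\bigcup_{x\in V(X_i')}B_x$. The graphs~$G_i$ are pairwise disjoint, and
$X_i'$ has a $k$-bounded decomposition over~$G_i$. By Lemma~\ref{lem:minor},
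each $H_i$ is a minor of~$G_i$. Hence $H$~is a minor of~$G$, contrary to its
choice.
\end{proof}

Let $\calM_t$ be the class of graphs without a $K_t$-minor.

\begin{cor}
For every $t\geq4$, we have $\calM_{t+1}^{(3)}\not\sqsubseteq\calM_t$.
\end{cor}

\begin{proof}
For $t\neq5$, there is a surface~$\Sigma$ in which $K_t$ embeds and $K_{t+1}$
does not. For $t=4$ take the sphere, and for $t=6$ the projective plane. For
$t\geq7$, the orientable genus of~$K_t$ is $\lceil(t-3)(t-4)/12\rceil$
by~\cite{RY}, and this is strictly increasing in~$t$. In each case
$\calE_\Sigma\subseteq\calM_{t+1}$ and $\calE_\Sigma\not\subseteq\calM_t$, so
Corollary~\ref{cor:minorclosed} applies.

For $t=5$ we use Theorem~\ref{thm:near}. We have $K_5\in\calN$. We also have
$\calN\subseteq\calM_6$, since deleting an edge from a graph with a
$K_6$-minor leaves a $K_5$-minor.
\end{proof}

Finally, we turn to drawings. As usual, edges are simple curves that pass
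through no vertex, and no three edges cross in one point. The \emph{local
crossing number} of a graph on a surface is the least~$k$ such that the graph
can be drawn there with at most $k$~crossings on each edge.

\begin{thm}\label{thm:lcr}
There are subcubic near-planar graphs with $n$~vertices whose local crossing
number in the plane is $\Omega(n^{1/8}/\log n)$.
\end{thm}

\begin{proof}
Apply Corollary~\ref{cor:subcubic}\,(b) to $H=K_5$ with the scales
$0,\dots,4$. We obtain a graph~$X$ with at most $100L^8$ vertices. Suppose
that it is drawn with at most $k$~crossings per edge. Let $x\sim x'$ if $x=x'$
or some edge at~$x$ crosses some edge at~$x'$. This is a $(6k+1)$-conflict
relation.

If $L>10\cdot5^5(6k+1)\ell$, there is a clean tracing of~$K_5$. Map each edge
$e=uv$ of~$K_5$ to the curve formed by a path from $y_u$ to~$y_v$ in $X[Y_e]$.
We get a continuous map from~$K_5$ to the plane under which disjoint edges
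have disjoint images. No such map exists, by the theorem of van
Kampen~\cite{vK}. Hence $k=\Omega(L/\log L)$. For large~$n$, choose the largest
$L=2^\ell$ with $100L^8\leq n$ and add isolated vertices.
\end{proof}

Near-planar graphs are toroidal, so subcubic toroidal graphs have unbounded
local crossing number. A polynomial bound also holds for any other pair of
surfaces.

\begin{cor}
If $\calE_\Sigma\not\subseteq\calE_\Gamma$, then there are $\varepsilon>0$ and
arbitrarily large graphs $X\in\calE_\Sigma^{(3)}$ whose local crossing number
on\/~$\Gamma$ is at least $|V(X)|^\varepsilon$.
\end{cor}

\begin{proof}
Fix $H\in\calE_\Sigma\setminus\calE_\Gamma$ without isolated vertices and set
$h:=|V(H'')|$. Let $X$ be the graph that Corollary~\ref{cor:subcubic}\,(a)
provides for $H''$ and a large number~$L$. Consider a drawing of~$X$
on~$\Gamma$ with at most $k$~crossings per edge. Turning the crossings into
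vertices and discarding parallel edges, we obtain a graph $G\in\calE_\Gamma$.
Let $B_x$ consist of~$x$ and all vertices of~$G$ that lie on an edge of~$X$
at~$x$. Then $|B_x|\leq3k+4$, and every vertex of~$G$ belongs to at most four
of these sets. So $X$ has a $(3k+4)$-bounded decomposition over~$G$. As $H$~is
not a minor of~$G$, Lemma~\ref{lem:minor} and Corollary~\ref{cor:subcubic}
imply that $L\leq10(3k+4)^2h^5\ell$. The claim follows from
$|V(X)|\leq4h^2L^{2h}$ by letting~$L$ grow.
\end{proof}

\section{Prospects and conclusion}\label{sec:concl}

All surfaces lie on the top level of the monadic second-order hierarchy.
First-order transductions distinguish them as finely as inclusion does, and
subcubic graphs suffice as witnesses. The lower bound uses no topology of the
input and no structure theorem for excluded minors. The surface is needed only
to accommodate the thickening.

For arbitrary minor-closed classes, $\sqsubseteq$~is not the same as
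inclusion. For instance, the graphs that become planar after deleting one
vertex are a transduction of the planar graphs, since the neighbourhood of
that vertex can be stored in a parameter.

\begin{oprob}
Which minor-closed classes~$\calD$ have the property that
$\calD\sqsubseteq\calM$ implies $\calD\subseteq\calM$ for every minor-closed
class~$\calM$?
\end{oprob}

Section~\ref{sec:near} exhibits two reasons why the subcubic members of a
minor-closed class can have unbounded local crossing number in the plane: the
class may contain all near-planar graphs or all projective-planar graphs. We
do not know whether there is a third one.

\begin{oprob}
Suppose that a minor-closed class omits a near-planar graph and a
projective-planar graph. Is the local crossing number of its members bounded
in terms of their maximum degree?
\end{oprob}

Finally, the exponent~$1/8$ in Theorem~\ref{thm:lcr} comes from giving the
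five vertices of~$K_5$ five different scales. We have no matching upper bound.

\end{document}
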